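\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cI}{\mathcal{I}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{mydef}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{eg}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

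\title{Quantitative equidistribution of random walks on nilmanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the quantitative equidistribution theorem of Bourgain, Furman, Lindenstrauss and Mozes from tori to arbitrary nilmanifolds. Earlier results of He, Lakrec and Lindenstrauss needed the spectral gap of the walk to be large compared with its growth on a central subgroup, and they conjectured that this comparison can be dropped. For walks by automorphisms we prove their conjecture when the central subgroup lies in the commutator subgroup, and also when the Zariski closure of the walk is perfect. We show that it is false without some restriction of this kind. We use polynomial orbits, for which there are bounds that do not depend on the coefficients. The main tool is a uniform lifting theorem, valid for any polynomially large family of affine maps of a nilmanifold.
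\end{abstract}

\maketitle

\section{Introduction}

Our starting point is a theorem of Bourgain, Furman, Lindenstrauss and Mozes on random walks on the torus. For a function $f$ on a compact Riemannian manifold put $\|f\|=\|f\|_\infty+\Lip(f)$, and for probability measures put
$$\cW(\nu,\nu')=\sup_{\|f\|\le 1}\Big|\int f\,d\nu-\int f\,d\nu'\Big|.$$
A probability measure $\mu$ on a group of Lipschitz maps has a \textit{finite exponential moment} if $\int\Lip(g)^\beta d\mu(g)<\infty$ for some $\beta>0$. We write $m_X$ for the Haar probability measure on $X$. The version below incorporates later work that removed a proximality assumption.

\begin{thm}[\cite{BFLM}, \cite{HS}, {\cite[Appendix A]{HLL}}]\label{thm: BFLM}
Let $d\ge2$ and let $\mu$ be a probability measure on $\GL_d(\bZ)$ with a finite exponential moment, whose support generates a group acting strongly irreducibly on $\bR^d$. Let $\lambda_1$ be its top Lyapunov exponent. For each $0<\lambda<\lambda_1$ there is a $C$ with the following property. If $x\in\bT^d$, $0<t<\frac12$, $m\ge C\log\frac1t$ and
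$$\cW(\mu^{*m}*\delta_x,m_{\bT^d})>t,$$
then $x$ is within $e^{-\lambda m}$ of a rational point with denominator at most $t^{-C}$.
\end{thm}

Now let $X=N/\Lambda$ be a nilmanifold, so that $N$ is a connected, simply connected nilpotent Lie group and $\Lambda$ is a lattice. Let $\Aut(X)$ be the group of automorphisms of $N$ that preserve $\Lambda$, and let $\Aff(X)=\Aut(X)\ltimes N$. We denote by
$$\pi:X\to T=N/[N,N]\Lambda\cong\bT^d$$
the maximal torus factor, and by $\bar g\in\GL_d(\bZ)$ the linear part of the map that $g\in\Aff(X)$ induces on $T$. Characters of $T$ are row vectors $a\in\bZ^d$, with the sup norm. Given a probability measure $\mu$ on $\Aff(X)$, we let $\Gamma\le\GL_d(\bZ)$ be the group generated by the $\bar g$ with $g$ in the support of $\mu$. We let $\bG$ be its Zariski closure and $\bG^\circ$ the identity component.

The qualitative behaviour of such walks is described by theorems of Benoist--Quint \cite{BQ} and Eskin--Lindenstrauss \cite{EL}, which give no rate. Rates are known for affine and for semisimple walks on tori \cite{HLL0,HS2}, and on certain quotients of simple Lie groups \cite{BH}. The study of rates on nilmanifolds was begun by He, Lakrec and Lindenstrauss \cite{HLL}, who formalised the conclusion of Theorem~\ref{thm: BFLM} as follows. A closed subgroup of $T$ has \textit{height} at most $h$ if its annihilator is generated by vectors of norm at most $h$.

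\begin{mydef}\label{def: equi}
A probability measure $\mu$ on $\Aut(X)$ is \textit{$\lambda$-equidistributing on $X$} if there is a $C$ with the following property. If $x\in X$, $0<t<\frac12$, $m\ge C\log\frac1t$ and $\cW(\mu^{*m}*\delta_x,m_X)>t$, then $x$ is within $e^{-\lambda m}$ of a point $x'$ such that $\pi(x')$ lies in a proper closed $\Gamma$-invariant subgroup of $T$ of height at most $t^{-C}$.
\end{mydef}

In \cite{HLL} the test functions are $\alpha$-H\"older. The resulting distance lies between constant multiples of $\cW$ and $\cW^\alpha$, so the notion is the same.

Let $Z\le N$ be a connected rational central subgroup preserved by the walk, and let $Y=N/Z\Lambda$. Write $e^{-\sigma}$ for the spectral radius of the averaging operator of $\mu$ on $L^2(X)\ominus L^2(Y)$. Write $\tau$ for the essential exponential growth rate of the walk induced on $\Aut(Z)$. We shall not need the exact definition of $\tau$, which is in \cite[Section 1.2]{HLL}.

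\begin{thm}[{\cite[Theorem 1.1]{HLL}}]\label{thm: HLL}
Suppose that $\mu$ has a finite exponential moment and that $\tau<2\sigma$. If $\mu$ is $\lambda$-equidistributing on $Y$, then it is $\lambda'$-equidistributing on $X$ for all $0<\lambda'<\lambda$.
\end{thm}

The inequality $\tau<2\sigma$ holds for walks with a spectral gap on Heisenberg nilmanifolds, where $\tau=0$. It is a real restriction once the action on the centre is not amenable. The free $2$-step nilpotent group on three generators is given in \cite[Section 2.4]{HLL} as an example that the theorem does not reach. One aim of this paper is to show that no such restriction is needed, and that Theorem~\ref{thm: BFLM} holds on every nilmanifold.

\begin{thm}\label{thm: example}
Let $X$ be a nilmanifold with $d=\dim T\ge2$. Let $\mu$ be a probability measure on $\Aut(X)$ with a finite exponential moment such that $\Gamma$ acts strongly irreducibly on $\bR^d$, and let $\lambda_1$ be the top Lyapunov exponent of this action. For each $0<\lambda<\lambda_1$ there is a $C$ with the following property. If $x\in X$, $0<t<\frac12$, $m\ge C\log\frac1t$ and
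$$\cW(\mu^{*m}*\delta_x,m_X)>t,$$
then $\pi(x)$ is within $e^{-\lambda m}$ of a rational point with denominator at most $t^{-C}$.
\end{thm}

In particular, the walk equidistributes exponentially fast whenever $\pi(x)$ is Diophantine, whatever the other coordinates of $x$ may be. Theorem~\ref{thm: example} is a special case of the following conjecture, which we state for walks by automorphisms.

\begin{conj}[{\cite[Conjecture 1.2]{HLL}}]\label{conj}
Let $\mu$ be a probability measure on $\Aut(X)$ with a finite exponential moment, and let $Z$ and $Y$ be as above. Suppose that
\begin{itemize}
\item[(i)] $\sigma>0$;
\item[(ii)] no proper affine subnilmanifold of $X$ that is invariant under a finite index subgroup of $\langle\operatorname{supp}\mu\rangle$ projects onto $Y$;
\item[(iii)] $\mu$ is $\lambda$-equidistributing on $Y$.
\end{itemize}
Then $\mu$ is $\lambda'$-equidistributing on $X$ for all $0<\lambda'<\lambda$.
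\end{conj}

We know of no progress on this conjecture beyond Theorem~\ref{thm: HLL}. Recall that a group is \textit{perfect} if it equals its commutator subgroup.

\begin{mainthm}\label{thm: conjecture}
Conjecture~\ref{conj} is true if $Z\subset[N,N]$. It is true for all $Z$ if $\bG^\circ$ is perfect. It is false in general: there is a finitely supported counterexample with $X=\bT^4$ and $\Gamma\cong\SL_2(\bZ)\times\bZ$.
\end{mainthm}

\subsection{Controlling factors}

The positive parts of Theorem~\ref{thm: conjecture} come from inequalities that hold for affine walks and for every initial distribution. By a \textit{factor} of $X$ we mean a quotient $p:X\to N/N'\Lambda$, where $N'$ is a connected rational normal subgroup preserved by the walk.

\begin{mydef}
A factor $p:X\to Y$ \textit{controls} $X$ if there are $c,C>0$ such that
$$\cW(\mu^{*n}*\nu,m_X)\le Ce^{-cn}+Ce^{Cn}\,\cW(p_*\nu,m_Y)$$
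for all $n\ge0$ and all probability measures $\nu$ on $X$.
\end{mydef}

\begin{mydef}
We say that $\mu$ is \textit{exponentially fleeing} if there are $c,C>0$ such that
$$\mu^{*n}\{g ~|~ a\bar g=b\}\le C\|a\|e^{-cn}$$
for all $n\ge0$ and all $a,b\in\bZ^d$ with $a\ne0$.
\end{mydef}

By Lemma~\ref{lemma: gap}, this holds whenever $T$ has no non-trivial factor torus on which $\Gamma$ acts through a virtually abelian group. That is the criterion of Bekka and Guivarc'h \cite{BG} for the action on $X$ to have a spectral gap.

\begin{mainthm}\label{thm: torus controls}
Let $X$ be a nilmanifold and let $\mu$ be an exponentially fleeing probability measure on $\Aff(X)$ with a finite exponential moment. Then the maximal torus factor $T$ controls $X$.
\end{mainthm}

Our next result descends further. Let $\Gamma^\circ=\Gamma\cap\bG^\circ$, and let $V_{ss}\subset\bQ^d$ be the sum of all simple $\Gamma^\circ$-submodules of the space of row vectors. Let $T_{ss}$ be the factor of $T$ with character group $V_{ss}\cap\bZ^d$. It is the largest factor torus on which the linear action is completely reducible.

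\begin{mainthm}\label{thm: perfect}
Let $\mu$ be a probability measure on $\Aff(T)$ with a finite exponential moment. Suppose that $\bG^\circ$ is perfect and fixes no non-zero character of $T$. Then $T_{ss}$ controls $T$.
\end{mainthm}

Together, Theorems~\ref{thm: torus controls} and \ref{thm: perfect} reduce such walks on nilmanifolds to semisimple walks on tori, the linear case of which is treated by He and de Saxc\'e \cite{HS2}.

\begin{eg}
Let $k,k'\ge2$, and let $\mu$ be a measure on $\SL_{k+k'}(\bZ)$ with a finite exponential moment such that
$$\bG=\left\{\begin{pmatrix}A&B\\0&D\end{pmatrix} ~\Big|~ A\in\SL_k,\ D\in\SL_{k'}\right\}.$$
Here $T_{ss}=\bT^{k'}$, to which Theorem~\ref{thm: BFLM} applies, so $\mu$ is $\lambda$-equidistributing on $\bT^{k+k'}$ for some $\lambda>0$. In \cite[Section 2.3]{HLL} block triangular walks are handled when the spectral gap of the block $D$ is large compared with the growth of the block $A$.
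\end{eg}

\subsection{A uniform lifting theorem}

Theorem~\ref{thm: torus controls} rests on the following result, in which there is no random walk at all. We write $N=N_1\supset N_2\supset\cdots$ for the lower central series.

\begin{mainthm}\label{thm: uniform}
Let $X=N/\Lambda$ be a nilmanifold of step $s\ge2$, let $Y=N/N_s\Lambda$ and let $\delta>0$. There are $c,C>0$, depending only on $X$ and $\delta$, with the following property. Let $R\ge1$, and let $\rho$ be a probability measure on $\{g\in\Aff(X) ~|~ \Lip(g)\le R\}$ such that
$$\rho\{g ~|~ a\bar g=b\}\le\|a\|R^{-\delta}\quad\text{for all } a,b\in\bZ^d \text{ with } a\neq0.$$
Then every probability measure $\nu$ on $X$ that projects to $m_Y$ satisfies
$$\cW(\rho*\nu,m_X)\le CR^{-c}.$$
\end{mainthm}

The approach has some resemblance to the work of Bulinski and Fish \cite{BF} on patterns in difference sets. They made quantitative certain consequences of the Benoist--Quint theorem by replacing the random walk with polynomial orbits. Hua's bound for such an orbit is independent of its coefficients, provided that the orbit flees certain cosets, and an increment argument disposes of the obstructions that remain. Our polynomial orbits are
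$$n\mapsto\big(g_0(h^n\Lambda),\dots,g_k(h^n\Lambda)\big)\in X^{k+1},$$
where the $g_i$ are drawn from $\rho$. Their coefficients are as large as $R$, so independence of the coefficients is exactly what we need. The part of Hua's bound is played by the theorem of Green and Tao \cite{GT}, and the part of the increment by a descent on the dimension.

Several ideas are borrowed. Cancelling the central variable by the Cauchy--Schwarz inequality is the method of \cite{HLL}. We apply it to sums of many frequencies, and such sums appear in \cite{HS}. The commutator step in Proposition~\ref{prop: correlation} is a form of an argument of Furstenberg and Weiss \cite{FW}. In the proof of Theorem~\ref{thm: perfect}, the use of the large spectrum and of ratios of differences goes back to \cite{BKT} and \cite{BGK}.

\begin{remark}
The non-commutativity of $N$ is essential in Theorem~\ref{thm: uniform}. If $\SL_d(\bZ)$ acts diagonally on $\bT^d\times\bT^d$, then the Haar measure of the diagonal projects to Haar measure on each coordinate and is fixed by every $\rho$. Nor can the spreading hypothesis on $\rho$ be omitted, since a single map $g$ merely permutes the measures that project to $m_Y$.
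\end{remark}

\section{Polynomial orbits on nilmanifolds}

We write $e(t)=\exp(2\pi it)$. In this section we use the terminology of \cite[Section 2]{GT} concerning Mal'cev bases and the metrics that they define. A \textit{horizontal character} of a nilmanifold $L/\Delta$ is a continuous homomorphism $\chi:L\to\bR/\bZ$ that vanishes on $\Delta$. In Mal'cev coordinates it is given by an integer vector, whose norm we denote by $|\chi|$. In these coordinates $n\mapsto h^n$ is a polynomial of bounded degree, and the constant in the next theorem does not depend on $h$.

\begin{thm}[{\cite[Theorem 2.9]{GT}}]\label{thm: GT}
For each $k$ there is a $C$ with the following property. Let $0<\eta<\frac12$, and let $L/\Delta$ be a nilmanifold of dimension at most $k$ with a $\frac1\eta$-rational Mal'cev basis adapted to its lower central series. Suppose that $h\in L$, $n_0\ge1$ and
$$\Big|\frac1{n_0}\sum_{n=1}^{n_0}f(h^n\Delta)-\int f\,dm_{L/\Delta}\Big|>\eta\|f\|$$
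for some Lipschitz function $f$. Then there is a non-trivial horizontal character $\chi$ with $|\chi|\le\eta^{-C}$ and $\|\chi(h)\|_{\bR/\bZ}\le\eta^{-C}/n_0$.
\end{thm}

Fix a nilmanifold $G/\Delta$ and a Mal'cev basis for it. A rational subspace of the Lie algebra has \textit{height} at most $q$ if it is spanned by integer vectors of norm at most $q$. The height of a connected rational subgroup is that of its Lie algebra. For $q\ge2$, intersections, annihilators, brackets and images under fixed rational maps of subspaces of height at most $q$ have height at most $q^{O(1)}$, by Cramer's rule. If $L\le G$ is connected and rational, we write $m_L$ for the $L$-invariant probability measure on $L\Delta/\Delta$.

\begin{lemma}[Dimension decrement argument]\label{lemma: decrement}
There is a $C=C(G/\Delta)$ with the following property. For each connected rational subgroup $W\le G$ and each $0<\eta<\frac12$, there is a connected rational subgroup $L\supset W$ of height at most $\eta^{-C}$ with $\cW(m_W,m_L)\le\eta$.
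\end{lemma}

\begin{proof}
Choose $h\in W$ that is not annihilated by any non-trivial horizontal character of $W/(W\cap\Delta)$. By Theorem~\ref{thm: GT}, the orbit $h^n\Delta$ equidistributes with respect to $m_W$.

Suppose that $L\supset W$ has height at most $q$, where $q\ge2$, and that $\cW(m_W,m_L)>\eta$. By \cite[Proposition A.10]{GT}, the nilmanifold $L/(L\cap\Delta)$ has a $q^{O(1)}$-rational Mal'cev basis adapted to its lower central series, whose vectors are rational combinations of height $q^{O(1)}$ of the fixed basis. By \cite[Lemma A.17]{GT}, restriction from $G/\Delta$ to $L/(L\cap\Delta)$ multiplies Lipschitz norms by at most $q^{O(1)}$. So Theorem~\ref{thm: GT} applies for all large $n_0$, with $(\eta/q)^{O(1)}$ in place of $\eta$.

Only finitely many characters can occur in its conclusion. Letting $n_0\to\infty$, we find a non-trivial horizontal character $\chi$ of $L/(L\cap\Delta)$ with $|\chi|\le(q/\eta)^{O(1)}$ and $\chi(h)=0$. It vanishes on the closure of the orbit of $h$, and hence on $W$. The identity component of $\ker\chi$ therefore contains $W$. It has smaller dimension than $L$, and height at most $(q/\eta)^{O(1)}$.

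Starting from $L=G$, this step can be repeated at most $\dim G$ times. The last subgroup obtained satisfies the lemma.
\end{proof}

\section{A correlation estimate for fleeing maps and proof of Theorem~\ref{thm: uniform}}

In this section $X$ has step $s\ge2$ and $Z=N_s$. The torus $Z/(Z\cap\Lambda)\cong\bT^{d'}$ acts on $X$ with quotient $Y$. A function $F$ has \textit{vertical frequency} $\xi\in\bZ^{d'}$ if $F(zx)=e(\xi z)F(x)$ for all $z\in\bT^{d'}$ and $x\in X$. For $g\in\Aff(X)$ we have $g(zx)=(g_Zz)\,g(x)$, where $g_Z\in\GL_{d'}(\bZ)$ has norm $O(\Lip(g))$.

\begin{mydef}
A map $g\in\Aff(X)$ \textit{$Q$-flees} a finite family $(g_i)_{i\in I}$ in $\Aff(X)$ if there is no relation
$$a\bar g+\sum_{i\in I}a_i\bar g_i=0$$
in which $a,a_i\in\bZ^d$ have norm at most $Q$ and $a\neq0$.
\end{mydef}

Such a relation would trap the points $(\pi(gx),(\pi(g_ix))_{i\in I})$ in a coset of a subgroup of small height. In the next proposition $g_0$ has to flee two families separately. It need not flee their union, and this will be important.

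\begin{prop}\label{prop: correlation}
For each $k$ there are $c,C>0$, depending only on $X$ and $k$, with the following property. Let $g_0,\dots,g_k\in\Aff(X)$ and let $\{1,\dots,k\}=I\cup I'$. Suppose that $g_0$ $Q$-flees $(g_i)_{i\in I}$ and also $Q$-flees $(g_i)_{i\in I'}$. If $\|F_i\|\le1$ for all $i$ and $F_0$ has a non-zero vertical frequency, then
$$\Big|\int_X\prod_{i=0}^kF_i(g_ix)\,dm_X(x)\Big|\le CQ^{-c}.$$
\end{prop}

\begin{proof}
We may assume that $Q$ is large. An affine map has the form $u\Lambda\mapsto h\gamma(u)\Lambda$ with $\gamma\in\Aut(X)$. Write $h=h'\ell$, with $\ell\in\Lambda$ and $h'$ in a fixed compact set. The map is then the automorphism $u\mapsto\ell\gamma(u)\ell^{-1}$, which has the same linear part on $T$, followed by translation by $h'$. Such a translation changes Lipschitz norms by a bounded factor and preserves vertical frequencies. Absorbing these translations into the $F_i$, we may assume that every $g_i$ is an automorphism.

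The integral is now $\int F_0\otimes\dots\otimes F_k\,dm_W$, where
$$W=\{(g_0(u),\dots,g_k(u)) ~|~ u\in N\}\le N^{k+1}.$$
Apply Lemma~\ref{lemma: decrement} to $X^{k+1}$ with $\eta=Q^{-c}$, where $c>0$ is small. It is enough to prove that $\int F_0\otimes\dots\otimes F_k\,dm_L=0$ for the resulting subgroup $L$.

Let $\mathfrak l$ and $\mathfrak n$ be the Lie algebras of $L$ and $N$. Call the image of a vector of $\mathfrak n$ in $\mathfrak n/[\mathfrak n,\mathfrak n]=\bR^d$ its \textit{horizontal part}. Let $E\subset(\bR^d)^{\{0\}\cup I}$ be the image of $\mathfrak l$ obtained by taking horizontal parts of the coordinates in $\{0\}\cup I$. If $c$ is small enough, the annihilator of $E$ is spanned by integer vectors $(a_i)$ of norm at most $Q$. Since $L\supset W$, each of them satisfies $\sum a_i\bar g_i=0$, so each has $a_0=0$.

It follows that $E\supset\bR^d\times\{0\}$. That is, for every $v\in\bR^d$ some vector of $\mathfrak l$ has horizontal part $v$ in coordinate $0$ and horizontal part $0$ in all coordinates of $I$. The same holds for $I'$.

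Given $v_1,\dots,v_s\in\bR^d$, we can therefore choose $l_1,\dots,l_s\in\mathfrak l$ such that $l_j$ has horizontal part $v_j$ in coordinate $0$, the horizontal parts of $l_1$ vanish on $I$, and those of $l_2$ vanish on $I'$. An $s$-fold bracket in $\mathfrak n$ depends only on the horizontal parts of its entries. Hence
$$[l_1,[l_2,\dots,l_s]]=\big([v_1,[v_2,\dots,v_s]],0,\dots,0\big).$$
These brackets span the Lie algebra of $Z\times\{1\}^k$, so $L$ contains this group and $m_L$ is invariant under it. The function $F_0\otimes\dots\otimes F_k$ transforms under it by a non-trivial character, so its integral vanishes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: uniform}]
All constants in this proof depend only on $X$ and $\delta$. Let $F$ have vertical frequency $\xi$ with $0<\|\xi\|\le R$, and suppose that $\|F\|\le1$. Put
$$\Phi(x)=\int F(gx)\,d\rho(g),\qquad\Phi^*(x)=\max_{z\in\bT^{d'}}|\Phi(zx)|.$$
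We first show that
\begin{equation}\label{eq: maximal}
\int_X\Phi^*\,dm_X\ll R^{-c}.
\end{equation}

Fix an integer $r$ with $r\delta/2\ge2d'+1$. For $\mathbf g=(g_1,\dots,g_r)$ with law $\rho^{\otimes r}$ let
$$S(\mathbf g)=\xi(g_1)_Z+\dots+\xi(g_r)_Z\in\bZ^{d'}.$$
This vector has norm $O(R^2)$, so it takes $O(R^{2d'})$ values. For each value $b$ of positive probability $p_b$, let $\rho_b$ be the law of $\mathbf g$ conditioned on $S=b$, and let
$$\Psi_b(x)=\int\prod_{i=1}^rF(g_ix)\,d\rho_b(\mathbf g).$$
Then $\Phi(zx)^r=\sum_bp_b\,e(bz)\Psi_b(x)$, so $\Phi^*(x)^{2r}\le\sum_bp_b|\Psi_b(x)|^2$ by the Cauchy--Schwarz inequality. Let $(\mathbf g,\mathbf g')$ have law $\bP=\sum_bp_b\,\rho_b\otimes\rho_b$. Integrating over $x$ gives
\begin{equation}\label{eq: coupling}
\int_X(\Phi^*)^{2r}dm_X\le\bE\int_X\prod_{i=1}^rF(g_ix)\overline{F(g_i'x)}\,dm_X(x).
\end{equation}

Let $Q=R^{\delta/(2d(r+1)+2)}$, and fix a family of at most $r$ affine maps. Summing over the possible relations, we see that the set of $g$ that do not $Q$-flee this family has $\rho$-measure at most
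$$(3Q)^{d(r+1)}QR^{-\delta}\ll R^{-\delta/2}.$$
We apply this to two events.

Let $\Omega_1$ be the event that some $g_i$ does not $Q$-flee $(g_j)_{j\ne i}$. The $g_i$ are independent, so $\bP(\Omega_1)\ll R^{-\delta/2}$.

Let $\Omega_2$ be the event that none of $g_1,\dots,g_r$ $Q$-flees $\mathbf g'$. Since $p_b\rho_b\le\rho^{\otimes r}$, we have $\bP\le\sum_b\rho^{\otimes r}\otimes\rho_b$. Under each measure in this sum, the $g_i$ are independent of each other and of $\mathbf g'$. Therefore
$$\bP(\Omega_2)\ll R^{2d'}R^{-r\delta/2}\le R^{-1}.$$

Outside $\Omega_1\cup\Omega_2$ some $g_i$ $Q$-flees both $(g_j)_{j\neq i}$ and $\mathbf g'$. Proposition~\ref{prop: correlation} then bounds the inner integral in \eqref{eq: coupling} by $O(Q^{-c})$. That integral always has absolute value at most $1$, so \eqref{eq: maximal} follows by H\"older's inequality, with a smaller $c$.

Now let $\|f\|\le1$, and let $f_\xi(x)=\int_{\bT^{d'}}f(zx)e(-\xi z)\,dz$. This function has vertical frequency $\xi$ and $\|f_\xi\|\ll1$. Convolving with a Fej\'er kernel on $\bT^{d'}$, we get for every integer $\ell\ge1$
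$$f=f_0+\sum_{0<\|\xi\|\le\ell}\alpha_\xi f_\xi+O(\ell^{-1/2}),\qquad0\le\alpha_\xi\le1.$$
The measure $\rho*\nu$ projects to $m_Y$, so $\int f_0\,d(\rho*\nu)=\int f\,dm_X$. For $0<\|\xi\|\le R$, form $\Phi^*$ from $F=f_\xi$. It is a function on $Y$, so
$$\Big|\int f_\xi\,d(\rho*\nu)\Big|\le\int\Phi^*d\nu=\int\Phi^*dm_X\ll R^{-c}.$$
Hence $\cW(\rho*\nu,m_X)\ll\ell^{d'}R^{-c}+\ell^{-1/2}$ for $\ell\le R$. Taking $\ell$ close to a small power of $R$ finishes the proof.
\end{proof}

\section{From uniform lifting to random walks (proof of Theorem~\ref{thm: torus controls})}

Let $\mu$ have a finite exponential moment. This property passes to factors. Since Lipschitz constants are submultiplicative, Markov's inequality gives a $K_0\ge1$ such that
\begin{equation}\label{eq: tail}
\mu^{*n}\{g ~|~ \Lip(g)>e^{K_0n}\}\le e^{-n}\quad\text{for all } n\ge1.
\end{equation}

\begin{lemma}\label{lemma: control}
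Let $p:X\to Y$ be a factor.
\begin{itemize}
\item[(a)] Suppose that for some $c>0$ we have $\cW(\mu^{*n}*\nu,m_X)\ll e^{-cn}$, uniformly over all $\nu$ with $p_*\nu=m_Y$. Then $Y$ controls $X$.
\item[(b)] If $Y$ controls $X$ and $Y'$ controls $Y$, then $Y'$ controls $X$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $\nu$ be arbitrary. By Kantorovich--Rubinstein duality there is a random pair $(x,y')$ with marginals $\nu$ and $m_Y$ such that $\bE\operatorname{dist}(p(x),y')\ll\cW(p_*\nu,m_Y)$. Choose measurably a point $x'\in p^{-1}(y')$ nearest to $x$. As $p$ is a submersion of compact manifolds, $\operatorname{dist}(x,x')\ll\operatorname{dist}(p(x),y')$. So the law $\nu'$ of $x'$ projects to $m_Y$ and satisfies $\cW(\nu,\nu')\ll\cW(p_*\nu,m_Y)$. By \eqref{eq: tail},
$$\cW(\mu^{*n}*\nu,\mu^{*n}*\nu')\le e^{K_0n}\cW(\nu,\nu')+2e^{-n},$$
and the hypothesis applies to $\nu'$.

(b) Let $w$ be the distance from $m_{Y'}$ to the projection of $\nu$. For $n=n_1+n_2$ the two hypotheses give
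$$\cW(\mu^{*n}*\nu,m_X)\ll e^{-cn_1}+e^{Cn_1}\big(e^{-cn_2}+e^{Cn_2}w\big).$$
Take $n_1=\lfloor\epsilon n\rfloor$ for a small $\epsilon>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: torus controls}]
We use induction on the step $s$. For $s=1$ we have $X=T$, and Lemma~\ref{lemma: control}(a) applies trivially. Let $s\ge2$ and $Y=N/N_s\Lambda$. The maximal torus factor of $Y$ is $T$, so $T$ controls $Y$.

Let $R=e^{K_0n}$ and let $\rho$ be $\mu^{*n}$ conditioned on $\Lip(g)\le R$. Since $\mu$ is exponentially fleeing, $\rho$ satisfies the hypothesis of Theorem~\ref{thm: uniform} for a fixed $\delta>0$ and all large $n$. Hence $\cW(\mu^{*n}*\nu,m_X)\ll R^{-c}+e^{-n}$ whenever $\nu$ projects to $m_Y$. By Lemma~\ref{lemma: control}, $Y$ controls $X$, and therefore so does $T$.
\end{proof}

\section{A sum-product estimate and proof of Theorem~\ref{thm: perfect}}

We use the following facts about finite non-empty subsets of an abelian group, all of which can be found in \cite[Chapters 2 and 6]{TV}. Here $K\ge2$.
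\begin{itemize}
\item (Ruzsa's triangle inequality.) $|A-B||C|\le|A-C||C-B|$.
\item (Pl\"unnecke--Ruzsa.) If $|A-A|\le K|A|$ then the iterated sumsets satisfy $|kA-k'A|\le K^{k+k'}|A|$.
\item (Ruzsa's covering lemma.) If $|B-A|\le K|A|$ then $B$ is covered by at most $K$ translates of $A-A$.
\item (Balog--Szemer\'edi--Gowers.) Let $\mathrm E(B,B')$ be the number of solutions of $b_1-b_1'=b_2-b_2'$ with $b_i\in B$ and $b_i'\in B'$. If $\mathrm E(B,B)\ge|B|^3/K$, then some $A\subset B$ has $|A|\ge K^{-O(1)}|B|$ and $|A-A|\le K^{O(1)}|A|$.
\end{itemize}

Let $\cA\subset M_d(\bQ)$ be a unital subalgebra, acting on the right on $V=\bQ^d$. Let $U\subsetneq V$ be a submodule that contains every simple submodule, and suppose that $V/U$ is semisimple. Put
$$\cK=\{q\in\cA ~|~ Vq\subset U\}.$$
Then $\cA/\cK$ is a product of simple algebras $\cA_i$. No non-zero submodule is transverse to $U$. The next proposition says that no large approximate submodule is either.

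\begin{prop}\label{prop: sum-product}
For each $\theta>0$ there is a $C=C(\cA,U,\theta)$ with the following property. Let $K,M\ge2$. Let $\Sigma\subset\cA$ be a set of integer matrices with entries bounded by $M$. Suppose that $\Sigma$ contains the identity, spans $\cA$, and has at least $M^\theta$ distinct images in each $\cA_i$. Let $A\subset\bZ^d$ be a finite set that meets each coset of $U$ in at most $K$ points and satisfies
$$|Ag-A|\le K|A|\quad\text{for all } g\in\Sigma.$$
Then $|A|\le K^C$.
\end{prop}

\begin{proof}
In this proof \textit{bounded} means bounded in terms of $\cA$, $U$ and $\theta$. An element of $\cA$ has \textit{complexity} at most $L$ if it is given by an expression that uses addition, subtraction, multiplication and at most $L$ occurrences of elements of $\Sigma$.

\medskip\noindent\textit{Step 1: if $q\in\cK$ has bounded complexity then $|Aq|\le K^{O(1)}$.}
Let $H=A-A$. By the Pl\"unnecke--Ruzsa inequality and the covering lemma, $H+H$ is covered by $K^{O(1)}$ translates of $H$. So is $Ag$ for $g\in\Sigma$, and hence so is $Hg$. If $Hq$ and $Hq'$ are covered by $K^{O(1)}$ translates of $H$, then so are $H(q\pm q')$ and $Hqq'$. Thus $Hq$ has such a covering whenever $q$ has bounded complexity.

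The set $A$ meets at least $|A|/K$ cosets of $U$, and $|A+H|\le K^3|A|$. So $H$ meets each coset of $U$ in at most $K^4$ points. If $q\in\cK$ then $Hq\subset U$, and therefore $|Aq|\le|Hq|\le K^{O(1)}$.

\medskip\noindent\textit{Step 2: multiplication by integers.}
Fix $i$, and call $w\in\cA$ \textit{visible} if its image in $\cA_i$ is non-zero. Since $\cA_i$ is simple and $\Sigma$ spans $\cA$, for any visible $w,w'$ there is a $g\in\Sigma$ such that $wgw'$ is visible. An \textit{$L$-witness} for an integer $n$ is a visible $w$ such that both $w$ and $nw$ have complexity at most $L$. The identity is a $2$-witness for $0$ and for $1$. If $w,w'$ are $L$-witnesses for $n,n'$, then a visible element $wgw'$ is an $O(L)$-witness for each of $n$, $n'$ and $n\pm n'$. In particular, boundedly many integers with bounded witnesses have a common bounded witness.

Fix a bounded $C_1$. We claim that every integer $n$ with $|n|\le M^{C_1}$ has a bounded witness. Choose $\Sigma_0\subset\Sigma$ with $|\Sigma_0|\ge M^\theta$ that maps injectively to $\cA_i$. Put $n_1=1$. Given $n_1,\dots,n_k$, let
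$$B_k=\{n_1g_1+\dots+n_kg_k ~|~ g_1,\dots,g_k\in\Sigma_0\}.$$
Call an integer $n\in[1,M^{C_1}]$ \textit{free} if $(b,g)\mapsto b+ng$ is injective on $B_k\times\Sigma_0$. If there is a free integer, let $n_{k+1}$ be the least one. Otherwise stop. We have
$$M^{\theta k}\le|B_k|\le(3kM^{C_1+1})^{d^2},$$
so the process stops after a bounded number of steps.

Suppose that $n_1,\dots,n_k$ have a common bounded witness $w$ and that $n\in[1,M^{C_1}]$ is not free. Then
$$n(g-g')=\sum_{j=1}^kn_j(g_j-g_j')$$
for some $g,g',g_j,g_j'\in\Sigma_0$ with $g\ne g'$. The element $g-g'$ is visible, so $w'=wh(g-g')$ is visible for some $h\in\Sigma$. Since
$$nw'=\sum_{j=1}^k(n_jw)h(g_j-g_j'),$$
it is a bounded witness for $n$. Now $n_{k+1}-1$ is either zero or not free, so $n_{k+1}$ also has a bounded witness. By induction this holds for all the $n_j$. When the process stops, no integer in $[1,M^{C_1}]$ is free, and the claim follows.

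\medskip\noindent\textit{Step 3: conclusion.}
Choose a basis $h_1,h_2,\dots$ of $\cA$ inside $\Sigma$. Apply Cramer's rule to a fixed basis of $\cK$ consisting of integer matrices. We find that $\cK$ is spanned by boundedly many elements $\kappa=\sum_jc_jh_j$ with integer coefficients $|c_j|\le M^{C_1}$, for some bounded $C_1$. For each $i$, Step 2 gives a common bounded witness $w_i$ for all these coefficients, with non-zero image in $\cA_i$. The elements
$$q=h_uw_ih_v\kappa=\sum_jh_u(c_jw_i)h_vh_j$$
lie in $\cK$ and have bounded complexity, and there are boundedly many of them. They span $\cI\cK$, where $\cI=\sum_i\cA w_i\cA$. The ideal $\cI$ has non-zero image in every $\cA_i$, so $\cI+\cK=\cA$.

Suppose that $b\in V$ is annihilated by all these $q$. Then $b\cI$ is a submodule annihilated by $\cK$. It is therefore semisimple, and so lies in $U$. Hence $b\in b\cI+b\cK\subset U$. The map $b\mapsto(bq)_q$ is thus at most $K$-to-one on $A$, and Step 1 gives $|A|\le K\prod_q|Aq|\le K^{O(1)}$.
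\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: perfect}]
Join $V_{ss}$ to $\bQ^d$ by a chain of $\Gamma$-submodules with simple quotients. This gives a chain of factor tori from $T$ down to $T_{ss}$, each of which inherits the hypotheses. By Lemma~\ref{lemma: control} it suffices to treat one link of the chain. So let $U\subset V=\bQ^d$ be a $\Gamma$-submodule containing $V_{ss}$ such that $V/U$ is simple, and let $Y$ be the corresponding factor. We must show that $\cW(\mu^{*n}*\nu,m_T)\ll e^{-cn}$ for all $\nu$ that project to $m_Y$.

Write $\widehat\nu(b)=\int e(bx)\,d\nu(x)$. By Fej\'er approximation it is enough to find $c>0$ such that, for all large $n$ and all such $\nu$,
\begin{equation}\label{eq: goal}
|\widehat{\mu^{*n}*\nu}(a)|\le e^{-cn}\quad\text{whenever } 0<\|a\|\le e^{cn}.
\end{equation}
The measures $\mu^{*n}*\nu$ also project to $m_Y$. We shall use the inequalities
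\begin{equation}\label{eq: basic}
|\widehat{\mu^{*n}*\nu}(a)|\le\int|\widehat\nu(a\bar g)|\,d\mu^{*n}(g),\qquad\sum_{b\in(a+U)\cap\bZ^d}|\widehat\nu(b)|^2\le1.
\end{equation}
The second is Bessel's inequality, since the characters in a coset of $U$ are orthonormal in $L^2(\nu)$. Let $0<c_0\le1$ be an exponent that works in Lemma~\ref{lemma: escape}(a) for the representation $V$, and also in Lemma~\ref{lemma: escape}(b).

If $\Gamma^\circ$ acts trivially on $V/U$, then $a\bar g$ stays in at most $[\Gamma:\Gamma^\circ]$ cosets of $U$. In this case \eqref{eq: basic} and Lemma~\ref{lemma: escape}(a) give $|\widehat{\mu^{*n}*\nu}(a)|^2\ll e^{-c_0n}$, as required.

Otherwise, by Clifford's theorem, $V/U$ is a sum of simple $\Gamma^\circ$-modules, none of which is trivial. Let $\cA$ be the $\bQ$-span of $\Gamma^\circ$. We are then in the setting of Proposition~\ref{prop: sum-product}, and $\Gamma^\circ$ has non-trivial image in each $\cA_i$.

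Let $J$ be a large integer. \textbf{Below, the constants in $O(l)$ do not depend on $J$}, and $l$ is large in terms of $J$. After absorbing fewer than $2J$ steps of the walk into $\nu$, we may assume that $n=2Jl$. For $0\le j\le J$ put
$$t_j=\exp(-3^{j-J}c_0l/2),\qquad\nu_j=\mu^{*(J-j)l}*\nu.$$
Thus $t_{j+1}=t_j^3$ and $t_j\ge e^{-c_0l/2}$. Suppose that $|\widehat{\mu^{*n}*\nu}(a)|\ge2t_0$ for some $a$ with $0<\|a\|\le e^l$. We will reach a contradiction if $J$ is large enough, and this will prove \eqref{eq: goal}.

Enlarge $K_0$ so that \eqref{eq: tail} also holds with the operator norm $\|\bar g\|$ in place of $\Lip(g)$. Let
$$E_j=\{b\in\bZ^d ~|~ \|b\|\le e^l(2e^{K_0l})^{J+j},\ |\widehat{\nu_j}(b)|\ge t_j\}.$$
By \eqref{eq: basic} and \eqref{eq: tail}, we have $\mu^{*Jl}\{g ~|~ a\bar g\in E_0\}\ge t_0-e^{-Jl}\ge t_0/2$. So $|E_0|\ge e^{c_0Jl/2}$ by Lemma~\ref{lemma: escape}(a). On the other hand $|E_J|\le e^{K_1Jl}$, for a constant $K_1$ independent of $J$. Let $j<J$ be the first index with $|E_{j+1}|\le e^{K_1l}|E_j|$. Then
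\begin{equation}\label{eq: large}
|E_j|\ge|E_0|\ge e^{c_0Jl/2}.
\end{equation}

Let $A\subset E_j$ be non-empty. Call a pair $(g,g')$ \textit{good for $A$} if $\|\bar g\|,\|\bar g'\|\le e^{K_0l}$ and $b\bar g-b'\bar g'\in E_{j+1}$ for at least $t_{j+1}|A|^2$ pairs $(b,b')\in A^2$. Let $b,b'$ be uniform in $A$ and let $g,g'$ have law $\mu^{*l}$, all independent. By \eqref{eq: basic} there are unimodular numbers $\omega_{b,g}$ such that
$$t_j\le\bE|\widehat{\nu_{j+1}}(b\bar g)|=\int_T\bE\big[\omega_{b,g}\,e(b\bar gx)\big]\,d\nu_{j+1}(x).$$
The Cauchy--Schwarz inequality gives
$$t_j^2\le\bE|\widehat{\nu_{j+1}}(b\bar g-b'\bar g')|\le\bP\big((g,g')\text{ is good for }A\big)+2t_{j+1}+2e^{-l}.$$
So $(g,g')$ is good for $A$ with probability at least $t_{j+1}$.

We use this twice. First take a pair that is good for $E_j$. Two further applications of the Cauchy--Schwarz inequality give
$$\mathrm E(E_j,E_j)\ge\mathrm E(E_j\bar g,E_j\bar g')\ge\frac{t_{j+1}^2|E_j|^4}{|E_{j+1}|}\ge e^{-O(l)}|E_j|^3.$$
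By the Balog--Szemer\'edi--Gowers theorem there is an $A\subset E_j$ with $|A|\ge e^{-O(l)}|E_j|$ and $|A-A|\le e^{O(l)}|A|$. By \eqref{eq: basic}, it meets each coset of $U$ in at most $t_j^{-2}\le e^l$ points.

Next let $(g,g')$ be good for this $A$. Some $y\in E_{j+1}$ has at least $t_{j+1}|A|^2/|E_{j+1}|$ representations as $b\bar g-b'\bar g'$. So the set $A'=A\bar g\cap(A\bar g'+y)$ has at least $e^{-O(l)}|A|$ elements, and the triangle inequality gives
$$|A\bar g-A\bar g'|\le\frac{|A-A|^2}{|A'|}\le e^{O(l)}|A|.$$
Fix a $g'$ that forms a good pair with a set of $g$ of measure at least $t_{j+1}$, and keep those $\bar g$ that lie in the most popular coset of $\Gamma^\circ$. We obtain a set $\Sigma'\subset\Gamma$ with
$$\mu^{*l}\{g ~|~ \bar g\in\Sigma'\}\gg e^{-c_0l/2}.$$
Pick $\gamma\in\Sigma'$ and put $\Sigma=\Sigma'\gamma^{-1}\subset\Gamma^\circ$. This set contains the identity, and its elements have entries at most $e^{O(l)}$. The triangle inequality through $A\bar g'$ shows that $|Ah-A|\le e^{O(l)}|A|$ for all $h\in\Sigma$.

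By Lemma~\ref{lemma: escape}(b), if an affine subspace $W\subset\cA$ does not contain $\Gamma^\circ$, then the event $\bar g\in\Sigma'\cap W\gamma$ has $\mu^{*l}$-measure $O(e^{-c_0l})$. Taking for $W$ a proper linear subspace, we see that $\Sigma$ spans $\cA$. Taking for $W$ the fibres of $\cA\to\cA_i$, we see that $\Sigma$ has at least $e^{c_0l/4}$ images in $\cA_i$.

Proposition~\ref{prop: sum-product} now applies with $K,M=e^{O(l)}$ and with $\theta$ independent of $J$. It gives $|A|\le e^{O(l)}$, and hence $|E_j|\le e^{O(l)}$. For large $J$ this contradicts \eqref{eq: large}.
\end{proof}

\section{The conjecture of He, Lakrec and Lindenstrauss (proofs of Theorems~\ref{thm: conjecture} and \ref{thm: example})}

In this section $\mu$ is a probability measure on $\Aut(X)$ with a finite exponential moment.

\begin{lemma}\label{lemma: transfer}
Let $p:X\to Y$ be a factor on which $\mu$ is $\lambda$-equidistributing.
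\begin{itemize}
\item[(a)] The walk on $Y$ is exponentially fleeing.
\item[(b)] If $Y$ controls $X$, then $\mu$ is $\lambda'$-equidistributing on $X$ for all $0<\lambda'<\lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\pi_Y:Y\to T_Y$ be the maximal torus factor.

(a) For a character $a\neq0$ of $T_Y$ put
$$\phi(y)=\int e(a\pi_Y(gy))\,d\mu^{*m}(g)=\sum_b\mu^{*m}\{g ~|~ a\bar g=b\}\,e(b\pi_Y(y)).$$
Each coefficient is at most $\int|\phi|\,dm_Y$. Apply Definition~\ref{def: equi} with $t=e^{-\epsilon m}$, where $\epsilon$ is small and $m$ is large. We have $|\phi(y)|\ll\|a\|t$, unless $\|b\pi_Y(y)\|_{\bR/\bZ}\ll t^{-C}e^{-\lambda m}$ for some $b$ with $0<\|b\|\le t^{-C}$. These exceptional $y$ have measure at most $t^{-O(1)}e^{-\lambda m}$, which is at most $t$ if $\epsilon$ is small enough.

(b) Suppose that $\cW(\mu^{*m}*\delta_x,m_X)>t$ and $m\ge C'\log\frac1t$, where $C'$ is large. Use the controlling inequality with $\nu=\mu^{*(m-n)}*\delta_x$, choosing $n=O(\log\frac1t)$ so that its first term is at most $t/2$. This gives
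$$\cW(\mu^{*(m-n)}*\delta_{p(x)},m_Y)>t^{O(1)}.$$
So $p(x)$ is within $e^{-\lambda(m-n)}$ of a point $y'$ such that $\pi_Y(y')$ lies in a proper closed invariant subgroup of height at most $t^{-O(1)}$. Lift $y'$ to a point $x'$ at distance $O(e^{-\lambda(m-n)})$ from $x$. This distance is at most $e^{-\lambda'm}$ if $C'$ is large. The preimage of the subgroup in $T$ is proper, closed and invariant, has height at most $t^{-O(1)}$, and contains $\pi(x')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: example}]
By Theorem~\ref{thm: BFLM}, $\mu$ is $\lambda$-equidistributing on $T$ for every $0<\lambda<\lambda_1$. By Lemma~\ref{lemma: transfer}(a) and Theorem~\ref{thm: torus controls}, $T$ controls $X$. As in the proof of Lemma~\ref{lemma: transfer}(b), we get $\cW(\mu^{*(m-n)}*\delta_{\pi(x)},m_T)>t^{O(1)}$ with $n=O(\log\frac1t)$. Now apply Theorem~\ref{thm: BFLM} with an exponent strictly between $\lambda$ and $\lambda_1$.
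\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: conjecture}]
For the two positive statements it suffices, by Lemma~\ref{lemma: transfer}(b), to show that $Y$ controls $X$. This is the case as soon as some factor of $Y$ controls $X$, because factor maps are Lipschitz.

Suppose that $Z\subset[N,N]$. Then $T$ is the maximal torus factor of $Y$. So $\mu$ is exponentially fleeing by (iii) and Lemma~\ref{lemma: transfer}(a), and $T$ controls $X$ by Theorem~\ref{thm: torus controls}.

Suppose instead that $\bG^\circ$ is perfect. Let $U\subset\bQ^d$ be spanned by the characters of $T$ that factor through $Y$. If a simple $\Gamma^\circ$-submodule $V'$ were not contained in $U$, we would have $V'\cap U=0$. The identity component $N'$ of the common kernel of the characters in $V'$ would then satisfy $N'Z=N$, and $N'\Lambda/\Lambda$ would contradict (ii). Hence $V_{ss}\subset U$, which means that $T_{ss}$ is a factor of $Y$.

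A non-zero character fixed by $\bG^\circ$ would lie in $U$ and have a finite orbit, contrary to Lemma~\ref{lemma: transfer}(a). So there is none, and $\mu$ is exponentially fleeing by Lemma~\ref{lemma: escape}(a). Theorems~\ref{thm: torus controls} and \ref{thm: perfect} and Lemma~\ref{lemma: control}(b) now show that $T_{ss}$ controls $X$.

It remains to give the counterexample. Let $(A,k)\in\SL_2(\bZ)\times\bZ$ act on $X=\bT^2\times\bT^2$ by
$$(A,k)(y,z)=(Ay,\ Az+kAy).$$
Let $\mu$ be the product of the uniform measure on a finite generating set of $\SL_2(\bZ)$ containing the identity and the uniform measure on $\{-1,0,1\}$. Take $Z=\{0\}\times\bR^2$, so that $Y$ is the first factor.

As an $\SL_2(\bZ)$-module, $\bQ^4$ is a sum of two copies of the standard module. So (i) holds by Lemma~\ref{lemma: gap}. A subspace of $\bR^4$ invariant under a finite index subgroup is invariant under $\SL_2(\bR)\times\bR$, and so is $0$, $Z$ or $\bR^4$. This gives (ii). Theorem~\ref{thm: BFLM} gives (iii) for some $\lambda>0$.

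Start the walk at $x=(y,0)$ with $y=(\sqrt2,\sqrt3)$. At time $m$ the $\bZ$-component of the walk vanishes with probability $\gg m^{-1/2}$, and then the second coordinate is $0$. The function $f=\max(m^{-1/2}-\operatorname{dist}(z,0),0)$ therefore has mean $\gg m^{-1}$ for $\mu^{*m}*\delta_x$, while its mean for $m_X$ is $O(m^{-3/2})$. Hence $\cW(\mu^{*m}*\delta_x,m_X)>m^{-2}$ for large $m$.

If $\mu$ were $\lambda'$-equidistributing on $X$, then $x$ would be within $e^{-\lambda'm}$ of a proper closed invariant subgroup of height $m^{O(1)}$. The annihilator of this subgroup contains a non-zero vector $(a_1,a_2)$ of norm $m^{O(1)}$, and by invariance it also contains $(a_2,0)$. Whether or not $a_2=0$, we obtain an $a\in\bZ^2$ with
$$0<\|a\|\le m^{O(1)}\quad\text{and}\quad\|ay\|_{\bR/\bZ}\le m^{O(1)}e^{-\lambda'm}.$$
Taking norms in $\bQ(\sqrt2,\sqrt3)$ shows that $\|ay\|_{\bR/\bZ}\gg\|a\|^{-3}$. This is a contradiction for large $m$.
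\end{proof}

\begin{remark}
The conjecture in \cite{HLL} is also made for affine walks, with a version of Definition~\ref{def: equi} that allows the translation parts to be perturbed. For affine walks our results are Theorems~\ref{thm: torus controls} and \ref{thm: perfect}. We do not treat affine walks that fail to be exponentially fleeing. Nor do we determine which walks satisfy the conjecture when $Z\not\subset[N,N]$ and $\bG^\circ$ is not perfect.
\end{remark}

\appendix
\section{Some facts about linear random walks}

These facts follow from \cite{BG} by standard arguments. Here $\mu$ is any probability measure on $\GL_d(\bZ)$, acting on row vectors, and $\Gamma$, $\bG$ and $\Gamma^\circ$ are as in the introduction. For an affine walk we apply them to the law of $\bar g$.

\begin{lemma}\label{lemma: gap}
Suppose that there is no non-zero invariant subspace of $\bQ^d$ on which $\Gamma$ acts through a virtually abelian group. Then the operator $P\phi(a)=\int\phi(ag)\,d\mu(g)$ on $\ell^2(\bZ^d\setminus\{0\})$ has spectral radius less than $1$. In particular, for some $c>0$ we have $\mu^{*n}\{g ~|~ ag=b\}\ll e^{-cn}$, uniformly in $a\neq0$ and $b$.
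\end{lemma}

\begin{proof}
By \cite[Theorem 1]{BG}, the hypothesis implies that $\Gamma$ has no almost invariant vectors in $L^2_0(\bT^d)\cong\ell^2(\bZ^d\setminus\{0\})$. If the spectral radius were $1$, there would be a $\zeta$ with $|\zeta|=1$ and unit vectors $\phi_k$ with $\|P\phi_k-\zeta\phi_k\|_2\to0$. As $P$ is an average of unitary operators, this forces $\|\phi_k(\cdot\,g)-\zeta\phi_k\|_2\to0$ for each $g$ in the support of $\mu$. The vectors $|\phi_k|$ would then be almost invariant. For the last assertion, note that the probability in question is $P^n1_{\{b\}}(a)\le\|P^n\|$.
\end{proof}

\begin{lemma}\label{lemma: escape}
Suppose that $\bG^\circ$ is perfect.
\begin{itemize}
\item[(a)] Consider an algebraic representation of $\bG$ on $\bQ^k$ in which $\Gamma$ preserves $\bZ^k$. There is a $c>0$ such that $\mu^{*n}\{g ~|~ vg=v'\}\ll e^{-cn}$, uniformly over $v,v'\in\bZ^k$ with $v$ not fixed by $\Gamma^\circ$.
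\item[(b)] There is a $c>0$ such that, uniformly over affine subspaces $W\subset M_d(\bQ)$,
$$\mu^{*n}\{g ~|~ g\in W,\ g\Gamma^\circ\not\subset W\}\ll e^{-cn}.$$
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $F$ be the space of $\Gamma^\circ$-fixed vectors, which is $\Gamma$-invariant. Suppose that $\Gamma$ acts through a virtually abelian group on an invariant subspace $F'/F$ of $\bQ^k/F$. Then $\bG^\circ$ acts on $F'$ through a solvable group. Being perfect, it acts trivially, so $F'=F$. Thus Lemma~\ref{lemma: gap} applies to the image of $\bZ^k$ in $\bQ^k/F$, where the image of $v$ is non-zero.

(b) Let $p_j(n)$ be the supremum of this probability over all $W$ of dimension at most $j$, and put $p_{-1}(n)=0$. The event is empty if $W\Gamma^\circ=W$, so suppose otherwise. An affine subspace of $M_d(\bQ)$ spans a linear subspace of $M_d(\bQ)\oplus\bQ$, and so is encoded by a primitive integer vector in an exterior power, unique up to sign. Applying (a) to that vector, we find that
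$$\mu^{*n}\{g ~|~ Wg^{-1}=W'\}\ll e^{-cn},$$
uniformly in $W$ and $W'$.

Write $g=g_1g_2$, where $g_1$ has law $\mu^{*\lfloor n/2\rfloor}$. Since $\Gamma^\circ$ is normal, the event says that $g_1\in Wg_2^{-1}$ and $g_1\Gamma^\circ\not\subset Wg_2^{-1}$. By the Cauchy--Schwarz inequality, the square of its probability is at most the probability that it holds both for $g_2$ and for an independent copy $g_2'$. Then either $Wg_2^{-1}=Wg_2'^{-1}$, or $g_1$ satisfies the same condition for the intersection of these two subspaces, which has smaller dimension. Hence
$$p_j(n)^2\le O(e^{-cn/2})+p_{j-1}(\lfloor n/2\rfloor),$$
and the result follows by induction on $j$.
\end{proof}

\end{document}
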